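# The Bray–Rutenberg Law and the Mixing Time of the 1d Long-Range Ising Model at Low Temperatures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Glauber dynamics of the ferromagnetic Ising chain with couplings $J(r)=r^{-\alpha}$, at a fixed low temperature, in a box of size $L$ with plus boundary condition. For every $\alpha\in(1,2)$, the mixing time and the lifetime of a minus droplet filling the box are shown to be of order exactly $L^\alpha$. This is the dynamical exponent predicted by Bray and Rutenberg. For $\alpha=2$ the same holds up to one logarithm in the lower bound.

## 1. Introduction

### 1.1. A brief history of droplet evaporation in Ising models

In 1962, Lifshitz [Li] argued that a droplet of size $L$ immersed in the opposite phase disappears in a time of order $L^2$. After the work of Huse and Fisher [HF] in 1987, this became a conjecture on the mixing time of the nearest-neighbor Ising model with plus boundary condition. In the plane and at a fixed low temperature, Martinelli [M1] proved the bound $\exp(L^{1/2+o(1)})$ in 1994. It was lowered to $\exp(L^\epsilon)$ by Martinelli and Toninelli [MT], and to $L^{O(\log L)}$ by Lubetzky, Martinelli, Sly and Toninelli [LMST]. In 2026, Ganguly and Gheissari [GG] obtained a polynomial bound. For zero temperature, see [CMST].

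In one dimension, the couplings $r^{-\alpha}$ produce coexisting phases when $\alpha\in(1,2]$, by the theorems of Dyson [D] and of Fröhlich and Spencer [FS]. In 1994, Bray and Rutenberg [BR, RB] predicted that the Lifshitz exponent $2$ is then replaced by $\alpha$. The two ends of a droplet of length $L$ attract each other with a force of order $L^{1-\alpha}$. If their velocity is proportional to the force, they meet after a time of order $L^\alpha$. Simulations support this picture; see Corberi, Lippiello and Politi [CLP].

Little has been proved about this dynamics. In 2019, van Enter, Kimura, Ruszel and Spitoni [EKRS] described nucleation in a fixed volume as the temperature tends to zero. At a fixed temperature, we know of no bound on the mixing time better than the one given by the general cut-width argument [BKMP]. That bound is $\exp(C\beta L^{2-\alpha})$ for $\alpha<2$ and $L^{C\beta}$ for $\alpha=2$.

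The difficulty is that thermal excitations have positive density, while the force tends to zero. Replacing the spins beyond distance $r$ from a wall by a ground state changes the field on the wall by an amount of order $r^{1-\alpha}$. This exceeds the force unless $r$ is comparable to $L$, so one has to control the response of the whole system.

The equilibrium tools for this descend from the contours of [FS]. Imbrie [I] built a cluster expansion on them for $\alpha=2$. Cassandro, Merola, Picco and Rozikov [CMPR] studied the position of a wall for part of the range of $\alpha$, with a large nearest-neighbor coupling. Affonso, Bissacot, Corsini and Welsch [ABCW] proved contour estimates without these restrictions.

In 2026, Bissacot and Corsini [BC] obtained a convergent expansion for all $\alpha\in(1,2]$ and proved that truncated correlations decay like the coupling; see [ABMRW] for higher dimensions. They bound the interaction of two contours by the coupling between two sites, at the price of factors that the contour weights absorb. They then use the fact that $r^{-\alpha}$ is stable under convolution. This idea is our starting point.

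### 1.2. Description of the results

Let $\Lambda=\{-L,\dots,L\}$ with $L\ge2$. Let $\mu^+$ be the Gibbs measure in $\Lambda$ with plus boundary condition and no field, and let $P_t$ be its heat-bath dynamics, with rate one per site. Put
$$t_{\rm mix}(L)=\inf\{t:\max_\sigma\|P_t(\sigma,\cdot)-\mu^+\|_{\rm TV}\le 1/4\}.$$

In Section 2, we extend the Fröhlich–Spencer contours to configurations containing a wall. In Section 3, we use the idea of [BC] to show that a birth-and-death process of contours is a contraction. This bounds the covariance of a local observable with an *arbitrary* function, which is what the dynamics requires.

In Section 4, we deduce that a wall has positive mobility and that the excitations change the force on it only slightly. In Section 5, we drag a wall across $\Lambda$ in an auxiliary system that lies below the true one. This gives the first result.

**Theorem 1.1.** *For every $\alpha\in(1,2]$ there is $\beta_0$ such that, for each $\beta\ge\beta_0$, some constant $C_\beta$ satisfies*
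$$t_{\rm mix}(L)\le C_\beta L^\alpha\qquad\text{for all }L.$$

In Section 6, we bound the speed of the walls by the entropy they dissipate. Let $T_L=L^\alpha$ if $\alpha<2$, and $T_L=L^2/\log L$ if $\alpha=2$.

**Theorem 1.2.** *For every $\alpha\in(1,2]$ there is $\beta_0$ such that, for each $\beta\ge\beta_0$, there is $c_\beta>0$ with the following property. For all $L$, the dynamics started from the all-minus configuration satisfies*
$$\frac1{|\Lambda|}\sum_{x\in\Lambda}\mathbb E\,\sigma_x(t)\le-\frac12\qquad\text{for }t\le c_\beta T_L .$$
*Moreover, $t_{\rm mix}(L)\ge c_\beta T_L$.*

Thus $t_{\rm mix}(L)\asymp L^\alpha$ for all $\alpha\in(1,2)$, with no logarithmic correction.

Several other ideas are borrowed. Birth-and-death processes of contours are due to Fernández, Ferrari and Garcia [FFG], and path coupling to Bubley and Dyer [BD]. Conditioning on a slow variable follows Lu and Yau [LY]. Weak Poincaré inequalities come from [RW] and were combined with annealing in [HMRW]; see [GS] for a recent use at low temperature. Monotone densities were exploited by Peres and Winkler [PW]. Bounds on speed by dissipation appear in [KO] and [SFS].

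## 2. Preliminaries

Write $s=\alpha-1\in(0,1]$. Constants $C$ depend only on $\alpha$ and on parameters that we fix in terms of $\alpha$. Constants $C_\beta,c_\beta$ may also depend on $\beta$. Throughout, $\beta$ exceeds a threshold depending only on $\alpha$.

### 2.1. The model and its dynamics

Let $J_{xy}=|x-y|^{-\alpha}$ for $x\ne y$, and $J_{xx}=0$. For a finite interval $V\subset\mathbb Z$ and a field $g$, consider the Gibbs measure in $V$ at inverse temperature $\beta$ for the formal Hamiltonian
$$-\sum_{x<y}J_{xy}\sigma_x\sigma_y-\sum_xg_x\sigma_x.$$
We denote it by $\mu^+_{V,g}$, $\mu^-_{V,g}$ or $\mu^{\rm D}_{V,g}$ according to the boundary condition. The Dobrushin condition $\rm D$ is plus on the left of $V$ and minus on its right.

For $x\in V$, put
$$j_V(x)=\sum_{y\notin V}J_{xy}\ \ge\ |V|^{-s}.\tag{2.1}$$
Suppose a set $P$ has density at most $\delta$ in every interval that is adjacent to $V$ and disjoint from it. Then summation by parts gives
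$$\sum_{y\in P\setminus V}J_{xy}\le\delta\, j_V(x),\qquad x\in V.\tag{2.2}$$

The heat-bath dynamics of a Gibbs measure $\mu$ flips the spin at $x\in V$ at rate $(1+e^{2\beta\sigma_x\phi_x})^{-1}$, where $\phi_x=g_x+\sum_yJ_{xy}\sigma_y$ is the local field. Let $\sigma^x$ be the flipped configuration. The Dirichlet form is $\mathcal E=\sum_{x\in V}\mathcal E_x$, where
$$\mathcal E_x(f)=\sum_{\{\sigma,\sigma^x\}}Q(\sigma,\sigma^x)\big(f(\sigma)-f(\sigma^x)\big)^2,\qquad Q(\sigma,\sigma^x)=\frac{\mu(\sigma)\mu(\sigma^x)}{\mu(\sigma)+\mu(\sigma^x)}.$$
We say that $\mu$ satisfies the weak Poincaré inequality ${\rm WP}(\tau,\eta)$ if
$${\rm Var}_\mu f\le\tau\,\mathcal E(f)+\eta\|f\|_\infty^2\qquad\text{for all }f.$$

We use three standard monotonicity facts [M2, PW].

- **(M1)** The Gibbs measures satisfy the FKG inequality. They increase stochastically with the total field acting on $V$, including the field of the boundary condition.
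- **(M2)** Run two heat-bath dynamics with the same clocks and uniform variables. Suppose their local fields on $\Lambda$ are ordered whenever their configurations on $\Lambda$ are. Then the order on $\Lambda$ is preserved. A frozen spin counts as having an infinite local field.
- **(M3)** $P_t$ preserves monotone functions. By reversibility, if a law has a monotone density with respect to $\mu^+$, so does its image under $P_t$.

### 2.2. Configurations as sets of spin flips

A finite set $\zeta\subset\mathbb Z^*=\mathbb Z+\frac12$ encodes the configuration $\sigma^\zeta_x=(-1)^{|\zeta\cap(-\infty,x)|}$. We call $\zeta$ even or odd according to the parity of $|\zeta|$. Even sets correspond to the plus boundary condition, and odd sets to the Dobrushin one.

We say that $\zeta$ *cuts* $\{x,y\}$ if $\sigma_x^\zeta\ne\sigma_y^\zeta$. An *inversion* is a pair $x<y$ with $\sigma^\zeta_x=-1$ and $\sigma^\zeta_y=+1$. Define
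$$H(\zeta)=4\sum_{\text{inversions }x<y}J_{xy}.$$
Sign changes alternate along each progression $x+r\mathbb Z$. So the number of cut pairs at distance $r$ is twice the number of inversions at distance $r$, plus $r$ if $\zeta$ is odd. Hence, for both boundary conditions, $H$ is the interaction energy up to an additive constant. The definition also shows that
$$\text{flipping the leftmost minus spin, or the rightmost plus spin, does not increase }H.\tag{2.3}$$

For an even set $\gamma$, let $I(\gamma)$ be the finite set of minus sites of $\sigma^\gamma$. Then $H(\gamma)=2\sum_{x\in I(\gamma),\,y\notin I(\gamma)}J_{xy}$, and therefore
$$H(\gamma)\ge2|\gamma|,\qquad H(\gamma)\ge2\sum_{x\in I(\gamma)}j_V(x)\quad\text{if }I(\gamma)\subset V.\tag{2.4}$$

Let $\Phi(\gamma,\zeta)$ be the sum of $4J_{xy}$ over the pairs cut by both $\gamma$ and $\zeta$. It is subadditive in each argument under the symmetric difference $\triangle$. Passing from $\zeta$ to $\zeta\triangle\gamma$ flips the spins of $I(\gamma)$, so
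$$H(\zeta\triangle\gamma)=H(\zeta)+H(\gamma)-\Phi(\gamma,\zeta)\qquad(\gamma\text{ even}).\tag{2.5}$$

### 2.3. Contours and walls

**Definition 2.1.** Let $M\ge8$. The *size* $\|\gamma\|$ of a nonempty finite set $\gamma\subset\mathbb Z^*$ is its diameter if $\gamma$ is even, and $\infty$ if $\gamma$ is odd. Two sets are *compatible* if
$${\rm dist}(\gamma,\gamma')>M\min(\|\gamma\|,\|\gamma'\|)^{3/2}.$$
An *$M$-partition* is a partition into pairwise compatible sets. A set is *irreducible* if its only $M$-partition is the trivial one. An even irreducible set is a *contour*, and an odd one is a *wall*.

The contours are those of [FS, I, BC]. Two odd sets are never compatible.

**Lemma 2.2.** *Every finite $\zeta\subset\mathbb Z^*$ has a unique $M$-partition into irreducible sets.*

*Proof.* The parts of an $M$-partition of an even set are even, so splitting a part never increases sizes. Hence an $M$-partition with the largest number of parts consists of irreducible sets.

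Let $P$ and $P'$ be parts of two $M$-partitions of $\zeta$. We show that $|P\cap P'|$ is even whenever $m=\min(\|P\|,\|P'\|)$ is finite, by induction on $m$. We may assume $\|P\|=m$ and $P\cap P'\neq\emptyset$. Any other part $P''$ of the second partition that meets $P$ is within distance $m$ of $P'$. This forces $\|P''\|<m$, so $|P\cap P''|$ is even. Since $|P|$ is even, so is $|P\cap P'|$.

It follows that $\|P\cap P'\|\le\|P'\|$ for every nonempty intersection. So the second partition induces an $M$-partition of $P$. If $P$ is irreducible, it lies in a single $P'$. Uniqueness follows by symmetry. ∎

We call these parts the contours and the wall of $\zeta$.

The *center* of a wall $\omega$ is the leftmost $X\in\mathbb Z^*$ that minimizes the number of sites where $\sigma^\omega$ and $\sigma^{\{X\}}$ differ. By minimality, every interval ending at $X-\frac12$ is at least half plus, and every interval starting at $X+\frac12$ is at least half minus. In particular $X\in\omega$, and the sets $\gamma_l=\omega\cap(-\infty,X)$ and $\gamma_r=\omega\cap(X,\infty)$ are even. If $\gamma=\gamma_l\cup\gamma_r$ is nonempty, we call it a *dressing at $X$*.

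**Lemma 2.3.** $H(\omega)\le H(\gamma)\le H(\gamma_l)+H(\gamma_r)\le(10/s)\,H(\omega)$.

*Proof.* The first two inequalities follow from (2.5) and $H(\{X\})=0$.

Let $x\in I(\gamma_l)$, and let $n$ be the number of sites in $[x,X)$. The inversions $x<y$ of $\gamma_l$ with $y<X$ are inversions of $\omega$. There are at least $n/2$ of them, so their couplings add up to at least $n^{-s}/2$. The couplings with $y>X$ add up to at most $2n^{-s}/s$. Thus $H(\gamma_l)\le(1+4/s)H(\omega)$. The argument for $\gamma_r$ is symmetric. ∎

### 2.4. Energy and entropy estimates

For contours, the next two lemmas are versions of estimates in [FS, ABCW]. We include proofs because we need them with arbitrarily small constants and in the presence of a wall.

**Lemma 2.4.** *There is $C_0$, independent of $M$, such that the following hold.*

(a) *If $\gamma$ is a contour of $\zeta$, then $\Phi(\gamma,\zeta\setminus\gamma)\le C_0M^{-s}H(\gamma)$.*

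(b) *If $\omega$ is the wall of $\zeta$ and $\gamma\subset\omega$ is even, then $\Phi(\gamma,\zeta\setminus\omega)\le C_0M^{-s}H(\gamma)$.*

*Proof.* Let $u(x)$ be the sum of $J_{xy}$ over those $y$ for which $\gamma$ cuts $\{x,y\}$. Then $\sum_xu(x)=H(\gamma)$.

Consider first a contour $\gamma'$ of $\zeta$ with ${\rm dist}(\gamma,\gamma')>M\|\gamma'\|^{3/2}$, and suppose $2^k\le\|\gamma'\|<2^{k+1}$. Put $r=M2^{3k/2}/4$, and let $N(\gamma')$ be the set of sites within distance $r$ of $\min\gamma'$. This set contains $I(\gamma')$ and has at least $r$ sites. For fixed $k$, the sets $N(\gamma')$ are disjoint.

No point of $\gamma$ is within $4r$ of $\min\gamma'$. Hence $u(x)\le(5/3)^2u(x')$ for $x,x'\in N(\gamma')$, and
$$\Phi(\gamma,\gamma')\le4\sum_{x\in I(\gamma')}u(x)\le\frac{96}{M2^{k/2}}\sum_{x\in N(\gamma')}u(x).$$
The sum over $\gamma'$ and $k$ is at most $CM^{-1}H(\gamma)$. This proves (b).

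In (a), the remaining parts of $\zeta\setminus\gamma$ are at distance more than $M\|\gamma\|$ from $\gamma$. A pair cut both by their union and by $\gamma$ has an endpoint in $I(\gamma)$ and length at least $(M-1)\|\gamma\|$. Such pairs contribute at most $C|I(\gamma)|(M\|\gamma\|)^{-s}$. By (2.1) and (2.4), $H(\gamma)\ge2|I(\gamma)|\,\|\gamma\|^{-s}$. ∎

From now on, we fix
$$\theta=s/20,\qquad\varepsilon=\theta^2/3,\qquad M\ge8\ \text{ such that }\ C_0M^{-s}\le\varepsilon\theta.\tag{2.6}$$

A *polymer* is a contour, or a dressing labeled by its center. It *represents* an irreducible set, namely the contour itself or the wall $\gamma\cup\{X\}$. Let $D(\gamma)$ be the diameter of that set, and let $x_\gamma=\min I(\gamma)$. Note that $|I(\gamma)|\le D(\gamma)$ and $H(\gamma)\ge4$. The collection of all polymers is translation invariant.

**Lemma 2.5.** *For all large $\lambda$, every polymer satisfies $D(\gamma)\le e^{\lambda H(\gamma)}$, and $\sum_{\gamma:\,x_\gamma=0}e^{-\lambda H(\gamma)}\le1$.*

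*Proof.* *Contours.* Let $\gamma=\{b_1<b_2<\dots\}$ and $T=\log D(\gamma)$. For $t\ge0$, partition $\gamma$ into the least possible number $n(t)$ of groups of consecutive points, each of diameter less than $e^t$. Call a group *isolated* if its distance to the rest of $\gamma$ exceeds $Me^{3t/2}$, and let $n'(t)$ count such groups. For $t\le T$ there are at least two groups, so irreducibility makes every isolated group odd.

The other groups can be merged, in twos and threes, into groups of diameter less than $5Me^{3t/2}$. With $t_0=\log5M$, this gives $n(3t/2+t_0)\le n(t)/2+n'(t)$. Integrating,
$$\int_0^Tn\le t_0|\gamma|+\frac34\int_0^Tn+\frac32\int_0^Tn'.$$

Let $N_r$ be the number of cut pairs at distance $r$. Suppose $t\le T$ and $2e^t\le r\le4e^t$. Each isolated group is straddled by at least $r/2$ pairs at distance $r$ that enclose no other point of $\gamma$. Hence $N_r\ge rn'(t)/2$. Since $\alpha\le2$,
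$$n'(t)\le8\sum_{2e^t\le r\le4e^t}r^{-\alpha}N_r,\qquad\text{so}\qquad\int_0^Tn'\le4H(\gamma).$$

Finally, $n(t)$ is at least the number of gaps $b_{i+1}-b_i\ge e^t$. Together with (2.4), these bounds give
$$\sum_i\big(1+\log(b_{i+1}-b_i)\big)\le CH(\gamma).$$
This bounds the diameter. Summing over the sequences of gaps shows that the contribution of contours to the series tends to $0$ as $\lambda\to\infty$.

*Dressings.* Let $\gamma$ be a dressing at $X$, and let $\gamma_1,\gamma_2,\dots$ be the contours of the even set $\gamma$. Removing them one at a time, (2.5) and Lemma 2.4(a) give $\sum_iH(\gamma_i)\le2H(\gamma)$.

Consider chains that start with $\{X\}$ and continue with distinct contours $\gamma_j$, each within $M\|\gamma_j\|^{3/2}$ of its predecessor. The union of $\{X\}$ and the contours reached by chains is compatible with every contour not reached. Since $\gamma\cup\{X\}$ is irreducible, every $\gamma_i$ is reached.

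Consecutive contours of a chain are compatible, so their diameters increase strictly. Hence $\gamma_i$ lies within $2M\|\gamma_i\|^{5/2}$ of $X$, which bounds $D(\gamma)$. It also bounds the sum of $e^{-\lambda H(\gamma)}$ over the dressings at $X$ by
$$\exp\Big(\sum_{\gamma'}e^{-\lambda H(\gamma')/2}\Big)-1,$$
where $\gamma'$ runs over the contours lying within $2M\|\gamma'\|^{5/2}$ of $X$. This tends to $0$ as $\lambda\to\infty$, by the first part. By translation invariance, fixing $X$ or fixing $x_\gamma$ gives the same sum. ∎

## 3. Polymers

In this section, we write the Gibbs measures as gases of interacting polymers and prove a covariance bound for these gases. We then compare the removal of a polymer with single spin flips.

### 3.1. The plus gas and the wall gases

Let $V$ be a finite interval, and let $V^*$ be the set of points of $\mathbb Z^*$ adjacent to a site of $V$. A field $g$ is *small on $V$* if $|g_x|\le\varepsilon j_V(x)$ for $x\in V$. It is then small on every subinterval. By (2.4), if $I(\gamma)\subset V$, flipping any subset of $I(\gamma)$ changes the field energy by at most $\varepsilon H(\gamma)$. All fields in this section are small.

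The polymers of the *plus gas* are the contours with $I(\gamma)\subset V$. For $X\in V^*$, the polymers of the *wall gas at $X$* are the dressings at $X$ and the contours compatible with $\{X\}$, again with $I(\gamma)\subset V$. Two polymers are compatible if the sets they represent are.

A family $\Gamma$ of pairwise compatible polymers encodes the set $\zeta=\bigcup\Gamma$ in the plus gas, and $\zeta=\{X\}\cup\bigcup\Gamma$ in the wall gas. We give it probability proportional to $e^{-\beta\mathcal H(\Gamma)}$, where
$$\mathcal H(\Gamma)=H(\zeta)-\sum_{x\in V}g_x\sigma^\zeta_x.$$
By Lemma 2.2, the plus gas is $\mu^+_{V,g}$. Likewise,
$$\mu^{\rm D}_{V,g}=\sum_{X\in V^*}q(X)\,\pi_X,\tag{3.1}$$
where $q$ is the law of the center of the wall and $\pi_X$ is the wall gas at $X$.

We write $\nabla_\gamma f(\Gamma)=f(\Gamma)-f(\Gamma\setminus\{\gamma\})$, which vanishes if $\gamma\notin\Gamma$. A site is *covered* if it lies in $I(\gamma)$ for some $\gamma\in\Gamma$. At an uncovered site, the spin is the same as for the empty family.

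### 3.2. Lattice site estimates

Following [BC, Section 6], we replace polymers by sites. Put $K(x)=(1+|x|)^{-\alpha}$ and $w(\gamma)=e^{\lambda H(\gamma)}$. One of $|x-y|$ and $|y-z|$ is at least $|x-z|/2$, so
$$\sum_yK(x-y)K(y-z)\le CK(x-z).\tag{3.2}$$
Say that $\gamma$ is *near* the site $z$ if $|x_\gamma-z|\le4MD(\gamma)^{3/2}$. This holds if $z\in I(\gamma)$. It also holds if $\gamma$ is a dressing at $z\pm\frac12$, or a contour incompatible with $\{z\pm\frac12\}$.

**Lemma 3.1.** *If $\lambda$ is large, then $w(\gamma)\ge D(\gamma)^3$ and the following hold.*

(a) *If $\gamma$ is near $z$, then $w(\gamma)K(x_\gamma-z)\ge1$.*

(b) *For every $z$, $\sum_{x\in I(\gamma)}J_{xz}\le w(\gamma)K(x_\gamma-z)$.*

(c) *Let $\gamma,\gamma'$ belong to the same gas. Put $\chi=1$ if they are incompatible or $I(\gamma)\cap I(\gamma')\ne\emptyset$, and $\chi=0$ otherwise. Then*
$$\Phi(\gamma,\gamma')+\chi H(\gamma)\le w(\gamma)w(\gamma')K(x_\gamma-x_{\gamma'}).$$

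*Proof.* By Lemma 2.5, for large $\lambda$ the weight $w(\gamma)$ exceeds any fixed multiple of $H(\gamma)D(\gamma)^3$. This gives (a). It also gives (b), because $J_{xy}\le4K(x-y)$ and $K(x+y)\le(1+|y|)^2K(x)$.

If $\chi=0$, then $\Phi(\gamma,\gamma')=4\sum_{x\in I(\gamma),\,y\in I(\gamma')}J_{xy}$, and the same inequalities prove (c). If $\chi=1$, then $|x_\gamma-x_{\gamma'}|\le3M(D(\gamma)D(\gamma'))^{3/2}$ and $\Phi(\gamma,\gamma')\le2H(\gamma)$, which proves (c) again. ∎

We fix $\lambda$ satisfying Lemmas 2.5 and 3.1.

**Lemma 3.2.** *In the plus gas and in the wall gases, the following hold for $\gamma\in\Gamma$.*

- **(P1)** $\nabla_\gamma\mathcal H(\Gamma)\ge\theta H(\gamma)$.
- **(P2)** $|\nabla_{\gamma'}\nabla_\gamma\mathcal H(\Gamma)|\le w(\gamma)w(\gamma')K(x_\gamma-x_{\gamma'})$ *for $\gamma'\ne\gamma$.*
- **(P3)** *The spins of $I(\gamma)$ can be flipped one at a time, in an order depending only on $\gamma$, so that the energy never exceeds $\mathcal H(\Gamma)+2\varepsilon H(\gamma)$.*

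*Proof.* By (2.5), the left side of (P2) is at most $\Phi(\gamma,\gamma')+4\sum_{x\in I(\gamma)\cap I(\gamma')}|g_x|$. Lemma 3.1(c) gives (P2). In (P1) and (P3), the field contributes at most $\varepsilon H(\gamma)$, so we consider only $H$.

Let $\gamma$ be a contour. By (2.5) and Lemma 2.4(a), $H(\zeta)\ge H(\zeta\setminus\gamma)+(1-\varepsilon)H(\gamma)$, which gives (P1). Flip $I(\gamma)$ from left to right. The intermediate sets are $(\zeta\setminus\gamma)\triangle\tilde\gamma$, where $H(\tilde\gamma)\le H(\gamma)$ by (2.3). Their energy is at most $H(\zeta\setminus\gamma)+H(\gamma)\le H(\zeta)+\varepsilon H(\gamma)$.

Let $\gamma$ be a dressing, and put $\omega=\gamma\cup\{X\}$ and $\xi=\zeta\setminus\omega$. By (2.5) and Lemmas 2.3 and 2.4(b),
$$H(\zeta)-H(\zeta\setminus\gamma)\ge H(\omega)-\Phi(\gamma,\xi)\ge(2\theta-\varepsilon)H(\gamma),$$
which gives (P1).

Flip $I(\gamma_l)$ from left to right, and then $I(\gamma_r)$ from right to left. The intermediate sets are $\tilde\omega\triangle\xi$, where $H(\tilde\omega)\le H(\omega)$ by (2.3). A pair cut by $\omega$ but not by $\tilde\omega$ has an endpoint in $I(\gamma_l)$ or in $I(\gamma_r)$. Since $\sigma^\omega$ is constant on each of these sets, the pair is cut by $\gamma_l$ or by $\gamma_r$. Therefore
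$$H(\tilde\omega\triangle\xi)-H(\zeta)\le\Phi(\xi,\omega)-\Phi(\xi,\tilde\omega)\le\Phi(\gamma_l,\xi)+\Phi(\gamma_r,\xi)\le\varepsilon H(\gamma),$$
by Lemmas 2.3 and 2.4(b) and the choice (2.6). ∎

From now on, a *gas* is any subset of the polymers of a plus gas or a wall gas, with any energy satisfying (P1) and (P2). This class is closed under forbidding polymers and under convex combinations of energies.

Put $p_\gamma=e^{-\theta\beta H(\gamma)}$ and $\kappa=e^{-\theta\beta}$. Note that $\beta\kappa\to0$ as $\beta\to\infty$. By (P1) and Lemma 2.5, for every gas $\pi$ and distinct polymers $\gamma_i$,
$$\pi(\gamma_1,\dots,\gamma_k\in\Gamma)\le\prod_ip_{\gamma_i},\qquad\qquad\sum_{\gamma:\,x_\gamma=x}w(\gamma)^{50}p_\gamma^{1/2}\le\kappa.\tag{3.3}$$
In particular, a given site is covered with probability at most $\sum_{x_\gamma=0}|I(\gamma)|p_\gamma\le\kappa$. By Lemma 3.1(a), some polymer near a given site is present with probability at most $C\kappa\le1/2$.

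**Lemma 3.3.** *Let $\delta>0$, and let $\beta$ be large in terms of $\delta$. In any gas, the probability that at least $\delta n$ sites of a given interval of $n$ sites are covered is at most $\delta n^{-10}$.*

*Proof.* By (3.3), a polymer with $|I(\gamma)|>\sqrt n$ covers a site of the interval with probability at most $n^{-19}$. Let $N$ count the sites of the interval covered by the other polymers, with multiplicity. By (3.3) and the inequality $e^t-1\le2t$ on $[0,1]$, we have $\pi(e^{N/\sqrt n})\le e^{2\kappa\sqrt n}$.

So the probability in question is at most $n^{-19}+e^{-\delta\sqrt n/2}$, which suffices for $n\ge n_0(\delta)$. For smaller $n$, Markov's inequality gives the bound $\kappa/\delta$, which suffices for large $\beta$. ∎

### 3.3. A covariance bound

**Theorem 3.4.** *Let $\pi$ be a gas and let $f$ be any function.*

(a) ${\rm Var}_\pi f\le2\sum_\gamma\pi[(\nabla_\gamma f)^2]$.

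(b) *If $|\nabla_\gamma u|\le w(\gamma)K(x_\gamma-z)$ for some site $z$ and all $\gamma$, then*
$$|{\rm Cov}_\pi(f,u)|\le2\sum_\gamma w(\gamma)K(x_\gamma-z)\,\pi|\nabla_\gamma f|.$$

(c) *If, in addition, $|\nabla_\gamma f|\le w(\gamma)\varphi(x_\gamma)$ for all $\gamma$, where $\varphi\ge0$, then*
$$|{\rm Cov}_\pi(f,u)|\le2\kappa\sum_yK(y-z)\varphi(y).$$

*Proof.* Let each polymer of $\Gamma$ die at rate $1$. Let a polymer $\gamma$ compatible with $\Gamma$ be born at rate $b_\gamma(\Gamma)=\pi(\Gamma\cup\{\gamma\})/\pi(\Gamma)\le p_\gamma$, and put $b_\gamma(\Gamma)=0$ otherwise. The generator $\mathcal L$ of this chain is reversible, and
$$-\pi(f\,\mathcal Lu)=\sum_\gamma\pi(\nabla_\gamma f\,\nabla_\gamma u).$$

Put $v(\gamma)=w(\gamma)K(x_\gamma-z)$, and define the distance between $\Gamma$ and $\Gamma'$ as $\sum_{\gamma\in\Gamma\triangle\Gamma'}v(\gamma)$. Subfamilies of compatible families are compatible. So Lipschitz constants for this distance can be tested on pairs $\Gamma$ and $\Gamma'=\Gamma\cup\{\gamma'\}$. For such a pair and $\gamma\ne\gamma'$, (P1), (P2) and Lemma 3.1(c) give
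$$|b_\gamma(\Gamma)-b_\gamma(\Gamma')|\le\beta p_\gamma w(\gamma)w(\gamma')K(x_\gamma-x_{\gamma'}).$$

Couple the two chains so that common polymers die together and births coincide as often as possible. The death of $\gamma'$ makes the chains agree. By (3.3) and (3.2), the expected distance changes at rate at most
$$-v(\gamma')+\beta\kappa\,w(\gamma')\sum_yK(x_{\gamma'}-y)K(y-z)\le-(1-C\beta\kappa)\,v(\gamma')\le-\tfrac12v(\gamma').$$
Thus, for small $t$, the kernel $1+t\mathcal L$ multiplies Lipschitz constants by at most $1-t/2$. Hence $e^{t\mathcal L}$ multiplies them by at most $e^{-t/2}$. Applied to an eigenfunction, this shows that the spectral gap is at least $1/2$, which is (a).

For (b), let $U=\int_0^\infty(e^{t\mathcal L}u-\pi(u))\,dt$. Then $|\nabla_\gamma U|\le2v(\gamma)$ and ${\rm Cov}_\pi(f,u)=\sum_\gamma\pi(\nabla_\gamma f\,\nabla_\gamma U)$. Part (c) follows from (b) and (3.3). ∎

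Taking $f$ and $u$ proportional to two spins in (c) recovers the two-point bound of [BC].

### 3.4. From polymers to single spins

Let $\mu$ be $\mu^+_{V,g}$ or $\mu^{\rm D}_{V,g}$, with $g$ small. In the second case, $\nabla_\gamma f$ is computed in the wall gas to which the configuration belongs.

**Lemma 3.5.** $\sum_\gamma p_\gamma^\theta\,\mu[(\nabla_\gamma f)^2]\le\mathcal E(f)$.

*Proof.* Suppose $\sigma$ contains $\gamma$, and remove $\gamma$ along the path of (P3). Every edge of this path has $Q\ge\frac12e^{-2\varepsilon\beta H(\gamma)}\mu(\sigma)$. Given $\gamma$, an oriented edge of the path determines $\sigma$. By the Cauchy–Schwarz inequality,
$$\mu[(\nabla_\gamma f)^2]\le4|I(\gamma)|\,e^{2\varepsilon\beta H(\gamma)}\sum_{x\in I(\gamma)}\mathcal E_x(f).$$
Multiply by $p_\gamma^\theta=e^{-3\varepsilon\beta H(\gamma)}$ and sum over $\gamma$. The coefficient of $\mathcal E_x(f)$ is at most $4\sum_{x_\gamma=0}|I(\gamma)|^2e^{-\varepsilon\beta H(\gamma)}$, which is at most $1$ by Lemma 2.5. ∎

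**Corollary 3.6.** *Let $|V|\le n$ and let $g$ be small. Then $\mu^+_{V,g}$ satisfies ${\rm WP}(2n^s,8n^{-9})$. For $\mu^{\rm D}_{V,g}$,*
$$\sum_Xq(X)\,{\rm Var}_{\pi_X}f\le2n^s\mathcal E(f)+8n^{-9}\|f\|_\infty^2.$$

*Proof.* By Theorem 3.4(a), in both cases it suffices to bound $2\sum_\gamma\mu[(\nabla_\gamma f)^2]$. If $p_\gamma\ge n^{-20}$, then $1\le n^sp_\gamma^\theta$, and Lemma 3.5 applies. Otherwise $\mu[(\nabla_\gamma f)^2]\le4\|f\|_\infty^2n^{-10}p_\gamma^{1/2}$, and we sum over $x_\gamma\in V$ using (3.3). ∎

## 4. The motion of a wall

In this section, we prove a weak Poincaré inequality for a wall held in place by a weak field. Let $V=\{-R,\dots,R\}$, and put
$$h=\varepsilon(3R)^{-s},\qquad B=\beta hR\ \ge\ \varepsilon\beta/3.$$
We take $R$ so large that $\beta h\le1$. For $a\in\mathbb Z^*$, define $g^a_x=h$ for $x<a$ and $g^a_x=-h$ for $x>a$. By (2.1), a field bounded by $h$ is small on every interval of at most $3R$ sites.

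We study $\nu_a=\mu^{\rm D}_{V,g^a}$ for $|a|\le R/4$, decomposed as in (3.1).

### 4.1. The mobility

**Lemma 4.1.** *For every $f$, the function $m(X)=\pi_X(f)$ satisfies*
$$\sum_{X:\,X,X+1\in V^*}\min\{q(X),q(X+1)\}\,\big(m(X+1)-m(X)\big)^2\le C_\beta\,\mathcal E(f).$$

*Proof.* Fix $X$ and let $z=X+\frac12$. Let $G$ be the event that $\Gamma$ consists of contours compatible with both $\{X\}$ and $\{X+1\}$. A family in $G$ belongs to both wall gases, and the two configurations it encodes differ only at $z$.

For $Y\in\{X,X+1\}$, define $u_Y$ on the wall gas at $Y$ as $\mathbf 1_G$ times the flip rate at $z$. The event $G$ forbids only polymers near $z$, so $\pi_Y(u_Y)\ge c_\beta$. We claim that
$$|\nabla_\gamma u_Y|\le\beta\,w(\gamma)K(x_\gamma-z).$$
If $\gamma$ is near $z$, this follows from $0\le u_Y\le1$ and Lemma 3.1(a). Otherwise, removing $\gamma$ changes neither $\mathbf 1_G$ nor $\sigma_z$. By Lemma 3.1(b), it changes $\phi_z$ by at most $2w(\gamma)K(x_\gamma-z)$. The rate is $\beta/2$-Lipschitz in $\phi_z$, which proves the claim.

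Let $\tilde m(Y)=\pi_Y(fu_Y)/\pi_Y(u_Y)$, so that $\tilde m(Y)-m(Y)={\rm Cov}_{\pi_Y}(f,u_Y)/\pi_Y(u_Y)$. We have $(\pi_Y|\nabla_\gamma f|)^2\le p_\gamma\,\pi_Y[(\nabla_\gamma f)^2]$. Hence Theorem 3.4(b) and Cauchy–Schwarz give
$$\big(\tilde m(Y)-m(Y)\big)^2\le C_\beta\Big(\sum_\gamma w(\gamma)^2K(x_\gamma-z)^2p_\gamma^{1-\theta}\Big)\sum_\gamma p_\gamma^\theta\,\pi_Y[(\nabla_\gamma f)^2].\tag{4.1}$$
The sum in parentheses is bounded, by (3.3).

For $\Gamma\in G$, the quantity $q(Y)\pi_Y(\Gamma)u_Y(\Gamma)$ does not depend on $Y$. It equals the weight $Q$ of the edge joining the two configurations encoded by $\Gamma$. So $\tilde m(X+1)-\tilde m(X)$ is the $Q$-weighted average of the increments of $f$ along these edges. Their total weight is $q(X)\pi_X(u_X)\ge c_\beta q(X)$. By Jensen's inequality,
$$q(X)\big(\tilde m(X+1)-\tilde m(X)\big)^2\le C_\beta\,\mathcal E_z(f).\tag{4.2}$$
Multiply (4.1) by $q(Y)$, combine it with (4.2), and sum over $X$. Lemma 3.5 completes the proof. ∎

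### 4.2. The force

**Lemma 4.2.** *If $z=X+\frac12\in V$, then*
$$\Big|\log\frac{q(X+1)}{q(X)}-2\beta g^a_z\Big|\le C\beta\kappa\,(R+1-|z|)^{-s}.$$

*Proof.* Write $d=R+1-|z|$, and note that $h\le d^{-s}$. Let $\Xi_X(V,g)$ be the sum of $e^{-\beta(\mathcal H(\Gamma)-\mathcal H(\emptyset))}$ over the families of the wall gas at $X$. By translation invariance,
$$\frac{q(X+1)}{q(X)}=e^{2\beta g^a_z}\,\frac{\Xi_X(V-1,g^{a-1})}{\Xi_X(V,g^a)}.$$
The fields $g^{a-1}$ and $g^a$ differ by $2h$ at a single site. The derivative of $\log\Xi_X$ with respect to the field at a site is bounded by $2\beta$ times the probability that the site is covered. So replacing $g^{a-1}$ by $g^a$ changes the logarithm by at most $4\beta\kappa h$.

Let $W=V\cup(V-1)$, with endpoints $z_-=-R-1$ and $z_+=R$. Let $\pi$ be the wall gas at $X$ in $W$ with field $g^a$, and let $u_\pm$ be the indicator that $z_\pm$ is not covered. Then
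$$\frac{\Xi_X(V-1,g^a)}{\Xi_X(V,g^a)}=\frac{\pi(u_+)}{\pi(u_-)},$$
and both probabilities are at least $1/2$. The plus gas $\pi^0$ in $W$ with zero field satisfies $\pi^0(u_+)=\pi^0(u_-)$, by reflection. It therefore suffices to prove
$$|\pi(u_\pm)-\pi^0(u_\pm)|\le C\beta\kappa d^{-s}.\tag{4.3}$$

By Lemma 3.1(a), $|\nabla_\gamma u_\pm|\le w(\gamma)K(x_\gamma-z_\pm)$. Let $G$ be the event that $\Gamma$ consists of contours compatible with $\{X\}$. Under both $\pi$ and $\pi^0$, it has probability at least $1/2$, and $|\nabla_\gamma\mathbf 1_G|\le w(\gamma)K(x_\gamma-z)$. By Theorem 3.4(c) and (3.2), conditioning on $G$ changes the mean of $u_\pm$ by at most $C\kappa d^{-\alpha}$.

The two conditioned measures are gases with the same polymers. By (2.5), the difference $F$ of their energies satisfies
$$|\nabla_\gamma F|\le\Phi(\gamma,\{X\})+2h|I(\gamma)|\le Cw(\gamma)\big((1+|x_\gamma-z|)^{-s}+h\big).$$
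Interpolate linearly between the energies. The mean of $u_\pm$ has derivative $-\beta\,{\rm Cov}(F,u_\pm)$. By Theorem 3.4(c), its absolute value is at most
$$C\beta\kappa\sum_yK(y-z_\pm)\big((1+|y-z|)^{-s}+h\big)\le C\beta\kappa d^{-s}.$$
In the last step, the terms with $|y-z|\ge d/2$ sum to at most $Cd^{-s}$. There are at most $d+1$ other terms, each at most $Cd^{-\alpha}$. This proves (4.3). ∎

### 4.3. The weak Poincaré inequality

**Theorem 4.3.** *We have $q(|X-a|>R/8)\le e^{-B/10}$. Moreover, $\nu_a$ satisfies*
$${\rm WP}\big(C_\beta R^{2s},\ 8R^{-9}+4e^{-B/10}\big).$$

*Proof.* For $|z|\le R/2$, the error in Lemma 4.2 is at most $\beta h$. So within the window $|X-a|\le R/8$, each step away from $a$ lowers $\log q$ by an amount between $\beta h$ and $3\beta h$. Since $1/(\beta h)\le R/8$, this implies $q(a)\le e^3\beta h$.

Let $X$ lie outside the window, and put $k=R+\frac32-|X|\ge1$. Summing Lemma 4.2 from $a$ to $X$ gives
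$$\log\frac{q(X)}{q(a)}\le-\frac B4+C\beta\kappa\Big(R^{1-s}+\log\frac{2R}k\Big)\le-\frac B8+\frac12\log\frac{2R}k.$$
Hence the mass outside the window is at most $CBe^{-B/8}\le e^{-B/10}$.

For $X>a$ in the window,
$$\sqrt{q(X)}\,|m(X)-m(a)|\le\sum_{a<Y\le X}e^{-\beta h(X-Y)/2}\sqrt{q(Y)}\,|m(Y)-m(Y-1)|,$$
and a symmetric bound holds for $X<a$. By Young's convolution inequality and Lemma 4.1,
$$\sum_Xq(X)\big(m(X)-m(a)\big)^2\le C_\beta h^{-2}\mathcal E(f)+4e^{-B/10}\|f\|_\infty^2.$$
The left side dominates ${\rm Var}_q\,m$. Since ${\rm Var}_{\nu_a}f={\rm Var}_q\,m+\sum_Xq(X){\rm Var}_{\pi_X}f$, Corollary 3.6 completes the proof. ∎

## 5. The upper bound

In this section, we move the point $a$ across $\Lambda$. This takes of order $L^{1-s}$ steps, each lasting a time of order $L^{2s}$. The first lemma is a variant of the annealing argument of [HMRW] that loses no logarithm.

**Lemma 5.1.** *Let $\mu_0,\dots,\mu_N$ be probability measures with $\mu_{k-1}\le\Delta\mu_k$. For $k\ge1$, suppose that $\mu_k$ is a Gibbs measure with dynamics $P^k_t$ and satisfies ${\rm WP}(\tau,\eta)$. If $0<\rho<1/2$ and $t=\tau\log(2\Delta/\rho^2)$, then*
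$$\|\mu_0P^1_t\cdots P^N_t-\mu_N\|_{\rm TV}\le2\rho+2\Delta N\sqrt\eta/\rho.$$

*Proof.* Since $\frac{d}{dt}{\rm Var}(P^k_tf)=-2\mathcal E(P^k_tf)$, the weak Poincaré inequality gives
$${\rm Var}_{\mu_k}(P^k_tf)\le e^{-2t/\tau}\,{\rm Var}_{\mu_k}f+\eta\|f\|_\infty^2.\tag{5.1}$$
Starting from $f_0=1$, we construct $f_k\ge0$ such that
$$f_k\mu_k\le\mu_0P^1_t\cdots P^k_t,\qquad{\rm Var}_{\mu_k}f_k\le2\rho^2,\qquad\mu_k(f_k)\ge1-2\Delta k\sqrt\eta/\rho.$$

Given $f_{k-1}$, let $f$ be the density of $f_{k-1}\mu_{k-1}$ with respect to $\mu_k$. Then $\mu_k(f^2)\le\Delta\mu_{k-1}(f_{k-1}^2)\le2\Delta$. Put $f_k=P^k_t(f\,\mathbf 1_{\{f\le\rho/\sqrt\eta\}})$. The truncation removes mass at most $2\Delta\sqrt\eta/\rho$, and (5.1) bounds the variance.

The distance in the statement is at most $\mu_N[(1-f_N)_+]\le1-\mu_N(f_N)+2\rho$. ∎

Write $\nu\preceq_\rho\nu'$ if there is a coupling in which $\sigma\le\sigma'$ on $\Lambda$ with probability at least $1-\rho$. The errors add when such relations are composed. Let
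$$\tilde\mu^+=\mu^+_{\Lambda,-\varepsilon j_\Lambda},\qquad\tilde\mu^-=\mu^-_{\Lambda,\varepsilon j_\Lambda}.$$
These are the Gibbs measures in $\Lambda$ with total field $\pm(1-\varepsilon)j_\Lambda$. Fix $\rho=1/220$.

**Lemma 5.2.** *There is an integer $A$, depending only on $\alpha$, such that for $R=8AL$ and $a_0=R/4-1/2$,*
$$\nu_{-a_0}\preceq_\rho\tilde\mu^-,\qquad\tilde\mu^+\preceq_\rho\nu_{a_0}.$$

*Proof.* The map $\sigma_x\mapsto-\sigma_{-x}$ exchanges the two statements, so we prove the second. Let $\delta=\min(\varepsilon/4,\rho/8)$. Consider the event that $X\ge AL-\frac12$ and that covered sites have density at most $\delta$ in every interval adjacent to $\Lambda$. By Theorem 4.3 and Lemma 3.3, its $\nu_{a_0}$-probability is at least $1-e^{-B/10}-4\delta\ge1-\rho$.

On this event, every minus site $y$ is covered or satisfies $y\ge AL$. By (2.2) and (2.1), if $A$ is large, then for $x\in\Lambda$,
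$$\sum_{y\notin\Lambda:\,\sigma_y=-1}J_{xy}\le\delta j_\Lambda(x)+C(AL)^{-s}\le2\delta j_\Lambda(x).$$
Thus, with probability at least $1-\rho$, the spins outside $\Lambda$ exert a field of at least $(1-\varepsilon)j_\Lambda$. Also, $g^{a_0}>0$ on $\Lambda$. Condition on the spins outside $\Lambda$ and apply (M1). ∎

*Proof of Theorem 1.1.* We may assume that $L$ is large in terms of $\beta$. Let $n=|\Lambda|$, and let $\ell^\pm_t$ be the law at time $t$ of the true dynamics started from all plus or all minus.

*Step 1: releasing the spins.* Let $g$ be small on $\Lambda$, and let $V_k$ consist of the first $k$ sites of $\Lambda$. The measures $\mu_k=\mu^+_{V_k,g}$, $0\le k\le n$, satisfy $\mu_{k-1}\le C_\beta\mu_k$, and $\mu_0$ is concentrated on the all-plus configuration. By Corollary 3.6 and Lemma 5.1, running their dynamics in succession leads within $3\rho$ of $\mu^+_{\Lambda,g}$ in total time $C_\beta n^{1+s}$.

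For $g=0$, this process lies above the true dynamics, by (M2). For $g=-\varepsilon j_\Lambda$, its global spin flip lies below the true dynamics. So, for some $t_1\le C_\beta L^\alpha$,
$$\ell^+_{t_1}\preceq_{3\rho}\mu^+,\qquad\tilde\mu^-\preceq_{3\rho}\ell^-_{t_1}.$$
By Lemma 5.2, $\nu_{-a_0}\preceq_{4\rho}\ell^-_{t_1}$.

*Step 2: dragging the wall.* The dynamics of each $\nu_a$ lies below the true dynamics on $\Lambda$. Indeed, the true spins outside $\Lambda$ are all plus, whereas under $\nu_a$ the spins beyond $R$ are minus. This lowers the local field at $x\in\Lambda$ by $2\sum_{y>R}J_{xy}\ge2(3R)^{-s}$, which outweighs $h$.

Move $a$ from $-a_0$ to $a_0$ in $N\le B+1$ steps of length at most $1/(\beta h)$. Each step changes $\beta$ times the energy by at most $2$, so Lemma 5.1 applies with $\Delta=e^4$. By Theorem 4.3, the final error is at most
$$2\rho+C(B+1)\big(R^{-4}+e^{-B/20}\big)\le3\rho.$$
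Here we used $\varepsilon\beta/3\le B\le\beta R$, taking first $\beta$ and then $L$ large. The time spent is at most $(B+1)C_\beta R^{2s}\le C_\beta L^{1+s}$. By (M2) and Lemma 5.2, $\tilde\mu^+\preceq_{8\rho}\ell^-_{t_2}$ for some $t_2\le C_\beta L^\alpha$.

*Step 3: removing the field.* Pass from $\tilde\mu^+$ to $\mu^+$ by switching off the field $-\varepsilon j_\Lambda$ one site at a time. These dynamics also lie below the true one. By Corollary 3.6 and Lemma 5.1, there is $T$ with $t_2\le T\le C_\beta L^\alpha$ and
$$\mu^+\preceq_{11\rho}\ell^-_T.$$
By (M2) and stationarity, we still have $\ell^+_T\preceq_{3\rho}\mu^+$.

*Step 4: coalescence.* By (M3), the laws $\ell_T^\pm$ have monotone densities. So their distances to $\mu^+$ are attained on increasing events, and $\|\ell^\pm_T-\mu^+\|_{\rm TV}\le11\rho=1/20$.

Run the two extremal processes $\sigma^\pm(t)$ under the monotone coupling. Let $E$ be the event that, for both signs, the density of $\ell^\pm_T$ at $\sigma^\pm(T)$ is at most $2$. Each condition fails with probability at most $2\|\ell^\pm_T-\mu^+\|_{\rm TV}$, so $\mathbb P(E)\ge4/5$.

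Conditionally on $E$, both laws at time $T$ have density at most $4$. By (5.1) and Corollary 3.6, at time $T'=T+20n^s\log n$ they are both within $Cn^{-4}$ of $\mu^+$. Since the processes are ordered,
$$\mathbb P\big(\sigma^+(T')\ne\sigma^-(T')\,\big|\,E\big)\le\sum_{x\in\Lambda}\mathbb E\big[\sigma^+_x(T')-\sigma^-_x(T')\,\big|\,E\big]\le Cn^{-3}.$$
Every other initial condition stays between these two. Hence all of them have coalesced by time $T'$ with probability at least $3/4$, and $t_{\rm mix}(L)\le T'\le C_\beta L^\alpha$. ∎

## 6. The lower bound

In this section, we start the true dynamics from $\mu^-_{\Lambda,0}$. Let $\ell_t$ be its law at time $t$, and let $\psi_t$ be the density of $\ell_t$ with respect to $\mu^+$. The function $\psi_0$ is proportional to $\exp(-2\beta\sum_xj_\Lambda(x)\sigma_x)$, so every $\psi_t$ is decreasing, by (M3).

The FKG inequality now gives a one-sided form of local equilibrium. For $U\subset\Lambda$ and every increasing event $E$,
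$$\ell_t(E\mid\sigma_{U^c})\le\mu^+(E\mid\sigma_{U^c}).\tag{6.1}$$

### 6.1. The ends of the droplet

By (2.1), we can fix an integer $A'\ge8$ with the following property. If $u\ge A'$ and $U$ is an interval with $|U|\le3u/A'$, then
$$\sum_{y:\,|y-x|\ge u/8}J_{xy}\le\frac\varepsilon4\,j_U(x),\qquad x\in U.\tag{6.2}$$
Next, fix $\delta\le\varepsilon/(200A')$ such that $1/\delta$ is an integer.

Let $P$ be the set of plus sites. For $0\le y\le L$, put
$$S(y)=\delta y-|P\cap[1,y]|,$$
and let $Y_+$ be the largest maximizer of $S$. Define $Y_-$ in the same way from the reflected configuration. By maximality,
$$|P\cap(Y_+-v,Y_+]|\le\delta v\qquad\text{for integers }0\le v\le Y_+.\tag{6.3}$$
We measure the droplet by
$$f=\big(\min(Y_+,Y_-)-L/2\big)_+.$$

Turning a minus spin at $z\ge1$ into a plus lowers $S(y)$ by one for $y\ge z$. So $Y_+$ either stays in place or jumps to a point below $z$. In particular, $f$ is decreasing.

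**Lemma 6.1.** *Uniformly in $t$ and $L$,*
$$\ell_t\Big[\sum_{z:\,\sigma_z=-1}\big(f(\sigma)-f(\sigma^z)\big)^2\Big]\le C.$$

*Proof.* By reflection, it suffices to consider $z\ge1$. Suppose that flipping $z$ changes $f$ and moves $Y_+$ to $Y_+-u$. Then $z\in(Y_+-u,Y_+]$, and the event
$$E_u=\big\{f>0,\ \ u\le Y_+,\ \ |P\cap(Y_+-u,Y_+]|>\delta u-1\big\}$$
occurs. So the sum over $z\ge1$ is at most $\sum_uu^3\mathbf 1_{E_u}$. We prove that $\ell_t(E_u)\le Cu^{-7}$, for which we may assume that $u$ is large.

Call an interval $U\subset\Lambda$ *shielded* if $\sum_{y\in P\setminus U}J_{xy}\le\frac\varepsilon2j_U(x)$ for all $x\in U$. Here $P$ includes the sites outside $\Lambda$. Call $U$ *dense* if $|P\cap U|\ge\delta|U|/6$.

Being shielded depends only on $\sigma_{U^c}$. It implies that the conditional Gibbs measure in $U$ is $\mu^-_{U,g}$ with a small field $g$. By (6.1) and Lemma 3.3, applied after a global spin flip,
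$$\ell_t(U\text{ is dense}\mid\sigma_{U^c})\le|U|^{-10}\qquad\text{whenever $U$ is shielded.}\tag{6.4}$$

*Finding a shielded dense interval.* Suppose that $E_u$ occurs and $Y_+=y$. Let $W$ be the set of sites in $(y-3u/2,y]$. Since $f>0$, we have $W\subset[-Y_-,Y_+]$.

We claim that $|P\cap W|\le7\delta u$. If $3u/2\le y$, this follows from (6.3). Otherwise $u>L/3$, and (6.3) and its mirror image give $|P\cap W|\le2\delta L+1\le7\delta u$.

Let $m=\lfloor u/A'\rfloor$, and let $\mathcal B$ be the union of all intervals in which $P\cap W$ has density greater than $\varepsilon/4$. A subfamily of these intervals covers each point of $\mathcal B$ once or twice. Hence
$$|\mathcal B|\le8|P\cap W|/\varepsilon<m.$$

By the definition of $E_u$ and by (6.3), the interval $(y-u,y-u/4]$ has at least $\delta u/2$ plus sites. It is covered by $A'$ subintervals of $m$ sites each. One of them, $U_0$, has at least $\delta m/2$ plus sites.

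On each side of $U_0$, choose a site outside $\mathcal B$ within distance $m$ of $U_0$. Let $U$ be the interval strictly between the two chosen sites. Then $m\le|U|\le3m$, and $U$ is dense. Also, $U$ lies in $W$, at distance at least $u/8$ from its complement. By (2.2), the sites of $(P\cap W)\setminus U$ contribute at most $\frac\varepsilon4j_U$. By (6.2), so do the sites outside $W$. Hence $U$ is shielded.

*Summing over the position.* Fix $y$, and an interval $U\subset W\cap\Lambda$ with $m\le|U|\le3m$. There are at most $Cu^2$ such intervals. Let $G_{y,U}$ be the event that $Y_+=y$ after all spins of $U$ are set to minus. It depends only on $\sigma_{U^c}$.

Setting these spins to minus adds to $S$ a nondecreasing function, which takes values in $[0,u]$ and is constant from $y$ on. Therefore
$$\{Y_+=y\}\subset G_{y,U}\subset G_y:=\big\{S(y)>S(y')\text{ for all }y'>y,\ \ S(y)\ge\max S-u\big\}.$$
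For a given configuration, the points $y$ for which $G_y$ occurs have distinct values of $S$. These values are multiples of $\delta$ in an interval of length $u$, so $\sum_y\mathbf 1_{G_y}\le u/\delta+1$. By (6.4),
$$\ell_t(E_u)\le\sum_y\sum_Um^{-10}\,\ell_t(G_{y,U})\le Cu^{-8}\sum_y\ell_t(G_y)\le Cu^{-7}.\qquad∎$$

### 6.2. Entropy dissipation

*Proof of Theorem 1.2.* By decreasing $c_\beta$, we may assume that $L$ is large. Let ${\rm Ent}(t)=\ell_t(\log\psi_t)\ge0$. From the form of $\psi_0$,
$${\rm Ent}(0)\le4\beta\sum_{x\in\Lambda}j_\Lambda(x)\le C\beta L^2/T_L.$$

In the sums below, $\sigma'$ is obtained from $\sigma$ by turning one minus into a plus. We abbreviate $\psi=\psi_t(\sigma)$, $\psi'=\psi_t(\sigma')$ and $Q=Q(\sigma,\sigma')$. By reversibility,
$$-\frac d{dt}\ell_t(f)=\sum Q\,(\psi-\psi')\big(f(\sigma)-f(\sigma')\big),\qquad-\frac d{dt}{\rm Ent}(t)=\sum Q\,(\psi-\psi')\log\frac\psi{\psi'}.$$
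Since $\psi\ge\psi'$, we have $(\psi-\psi')^2/\psi\le(\psi-\psi')\log(\psi/\psi')$. Also, $Q\psi\le\ell_t(\sigma)$. By Cauchy–Schwarz and Lemma 6.1,
$$\Big(\frac d{dt}\ell_t(f)\Big)^2\le-C\,\frac d{dt}{\rm Ent}(t).$$
Integrating and applying Cauchy–Schwarz in time,
$$\ell_0(f)-\ell_t(f)\le\sqrt{Ct\,{\rm Ent}(0)}\le L\sqrt{C\beta t/T_L}.\tag{6.5}$$

The inequality $S(Y_+)\ge S(L)$ gives $\delta(L-Y_+)\le|P\cap[1,L]|$. Under $\ell_0$, each site of $\Lambda$ is plus with probability at most $\kappa$. Hence
$$\ell_0(f)\ge L/2-2\kappa L/\delta\ge0.49L.$$
By (6.5), $\ell_t(f)\ge0.48L$ for $t\le c_\beta T_L$.

By (6.3) and its mirror image,
$$|P\cap\Lambda|\le2\delta L+1+2\big(L-\min(Y_+,Y_-)\big)\le2\delta L+1+4(L/2-f).$$
So for $t\le c_\beta T_L$, the expected fraction of plus sites is below $1/4$. By (M2), the same holds from the all-minus start. This is the first assertion.

Under $\mu^+$, the mean magnetization per site is at least $1-2\kappa\ge1/2$. Hence the total variation distance from $\mu^+$ is at least $1/2$ up to time $c_\beta T_L$. ∎

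## 7. Concluding Remarks

Theorems 1.1 and 1.2 determine the order of the mixing time for every $\alpha\in(1,2)$, with no assumption on the nearest-neighbor coupling. For $\alpha=2$, they leave a factor $\log L$. It arises because (6.5) lets the walls spend the whole free energy of the droplet, which is of order $\log L$, on the first halving of its length. We expect the true order to be $L^2$.

We have established the Bray–Rutenberg exponent for a single droplet. The corresponding growth law $t^{1/\alpha}$ after a quench from infinite temperature involves many walls and is not proved here.

Two further questions are the extension to all temperatures below the critical one and the order of the spectral gap. The time scale in Theorem 4.3 suggests that the inverse gap is of order $L^{2\alpha-2}$.
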